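\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\def \rr {\mathbb{R}}
\def \eps {\epsilon}
\def \K {\mathcal{K}}
\def \G {\mathcal{G}}
\def \Rem {\mathcal{R}}

\title[Neumann isospectral domains in dimension three]{Compactness of Neumann isospectral domains in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J53, Secondary 35K08, 35P20, 53A05}
\keywords{isospectral sets, Neumann Laplacian, heat trace, concentration of curvature}

\begin{document}
\begin{abstract}
We prove that the smooth bounded domains of $\rr^3$ sharing a given Neumann spectrum form a precompact family in the $C^\infty$ topology. The spectrum bounds the second fundamental form of the boundary with all its derivatives, and it yields a uniform interior ball condition. No assumption is made on the topology, the convexity or the size of the curvature.
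\end{abstract}
\maketitle

\section{Introduction and statement of the result}
Let $\Omega\subset\rr^3$ be a domain, by which we always mean a bounded connected open set with $C^\infty$ boundary $\Sigma$. Its Neumann spectrum is the sequence $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ of the eigenvalues of
\begin{equation*}
-\Delta u=\lambda u\hbox{ in }\Omega,\qquad \partial_\nu u=0\hbox{ on }\Sigma .
\end{equation*}
Kac \cite{kac} asked whether a domain is determined by its spectrum. Since the planar examples of Gordon-Webb-Wolpert \cite{gww}, this is not expected in general. A basic weaker question is whether the spectrum determines the domain up to a compact set. We answer it in dimension three. Below, $A$ is the second fundamental form of $\Sigma$.

\begin{theorem}\label{th:main}
Let $\mathcal I$ be a set of domains of $\rr^3$ with the same Neumann spectrum. Then there exist $r_0>0$ and constants $(C_m)_{m\geq0}$ such that for all $\Omega\in\mathcal I$,
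\begin{equation}\label{est:main}
\sup_\Sigma|\nabla^mA|\leq C_m\hbox{ for all }m\geq 0,
\end{equation}
and every point of $\Sigma$ lies on the boundary of a ball of radius $r_0$ contained in $\Omega$.

Moreover, let $(\Omega_\alpha)_\alpha$ be a sequence in $\mathcal I$. Up to translations and extraction, there exist a compact manifold with boundary $M$ and diffeomorphisms $\Phi_\alpha:M\to\overline{\Omega}_\alpha$ that converge in $C^\infty(M,\rr^3)$ to an immersion $\Phi$. The map $\Phi$ is injective in the interior of $M$, and the flat metric that it induces has the same Neumann spectrum. In particular, $\mathcal I$ contains finitely many diffeomorphism types.
\end{theorem}
The limit is a smooth flat manifold with boundary. We do not exclude that its boundary touches itself from the outside.

\smallskip\noindent The study of isospectral sets began in the plane. Melrose \cite{melrose} used the heat invariants to bound the curvature of the boundary in $C^\infty$. Osgood-Phillips-Sarnak \cite{ops1,ops2} added the determinant of the Laplacian, and obtained smooth compactness for closed surfaces and for plane domains with the Dirichlet condition. There are analogous results for exterior plane domains by Hassell-Zelditch \cite{hz}, and for the planar Steklov problem by Jollivet-Sharafutdinov \cite{js} and Jin-Wang \cite{jw}.

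\smallskip\noindent In higher dimension, the literature deals with closed manifolds. Brooks-Perry-Yang \cite{bpy} and Chang-Yang \cite{cy} treated a conformal class on a three-manifold. Anderson \cite{anderson}, Brooks-Perry-Petersen \cite{bpp} and Zhou \cite{zhou} proved compactness under additional geometric bounds. For closed three-manifolds, the additional bound in Anderson's criterion was recently removed by Li-Wu-Zhou \cite{lwz}. We refer to Datchev-Hezari \cite{dh} for a survey. We know of no published extension of the planar theorems to Euclidean domains of dimension at least three.

\smallskip\noindent There are two obstacles. First, the problem is critical. The first coercive heat invariant controls $\int_\Sigma|A|^2$, which is invariant under dilations. Curvature may therefore concentrate, for instance on small necks, and then the higher invariants give no uniform bound. Second, the Neumann problem has no domain monotonicity and is very unstable (see Hempel-Seco-Simon \cite{hss}). A bound on $\int_\Sigma|A|^2$ allows thin fins, whose effect on the heat trace has no definite sign. It also allows small chambers attached by tiny necks, which create low eigenvalues.

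\smallskip\noindent Our approach is to write the heat trace as an integral over $\Sigma$, through Green's representation formula. Away from the places where $\Omega$ is thin or strongly curved, the curvature is a small scale-invariant perturbation. There we justify the multiple reflection expansion of Balian-Bloch \cite{bb} to second order, with an error that involves only the $L^2$ norm of $A$ and is uniform with respect to the position of the bad set. This expansion is used twice. At the scale where thin parts are most abundant, they make the heat trace too large. Slightly above the smallest scale of curvature, the concentrated curvature has become invisible while no chamber is yet cut off, and the heat trace is too small. Exhausting the concentration points and treating the rest as a small scale-invariant term in a representation formula is a scheme from critical elliptic equations, see Druet-Hebey-Robert \cite{dhr} and, without a maximum principle, Robert \cite{robert}.

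\smallskip\noindent The analytic tools are stated in Section \ref{sec:density}. Theorem \ref{th:main} is deduced from them in Sections \ref{sec:thin} and \ref{sec:proof}, and they are proved in Sections \ref{sec:heat} to \ref{sec:reg}.

\section{Heat invariants and notations}\label{sec:prelim}
We let $\nu$ be the inner unit normal and $H:=\hbox{tr}\,A$, with $H>0$ for a ball. Integrals over subsets of $\Sigma$ are taken with respect to area, and $|\G|$ is the area of $\G\subset\Sigma$. We write $B_s(\G)$ for the open $s$-neighborhood of $\G\subset\rr^3$, and
$$d(x):=\hbox{dist}(x,\Sigma),\qquad E(x,s):=\int_{\Sigma\cap B_s(x)}|A|^2,\qquad \Gamma_s(w):=(4\pi s)^{-3/2}e^{-|w|^2/4s}.$$
Radial functions of $w$ are also viewed as functions of $|w|$. The Neumann heat kernel of $\Omega$ is $p(t,x,y)$. It is positive and symmetric, and $\int_\Omega p(t,x,\cdot)=1$.

As $t\to0$, one has $\sum_ie^{-t\lambda_i}\sim\sum_{j\geq0}a_jt^{(j-3)/2}$, where (Branson-Gilkey \cite{bg}, Gilkey \cite{gilkey})
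\begin{equation*}
a_0=(4\pi)^{-3/2}\hbox{Vol}(\Omega),\qquad a_1=\kappa_1|\Sigma|,\qquad a_2=\kappa_2\int_\Sigma H,\qquad a_3=\int_\Sigma q(A),
\end{equation*}
\begin{equation*}
\kappa_1:=\frac1{16\pi},\qquad\kappa_2:=\frac{(4\pi)^{-3/2}}3,\qquad q(A):=\frac{13(\hbox{tr}\,A)^2+2|A|^2}{1536\pi}.
\end{equation*}
For $j\geq2$, $a_j$ is the integral over $\Sigma$ of a universal combination of complete contractions of tensors $\nabla^{i_1}A\otimes\cdots\otimes\nabla^{i_l}A$ with $\sum_k(i_k+1)=j-1$. The expansion holds on every compact flat three-manifold with boundary, uniformly in compact smooth families. Hence the spectrum determines the volume, the area, a bound
\begin{equation}\label{bnd:E0}
\int_\Sigma|A|^2\leq E_0,
\end{equation}
and the function
\begin{equation}\label{def:rem}
\Rem(t):=\sum_ie^{-t\lambda_i}-a_0t^{-3/2}-a_1t^{-1}-a_2t^{-1/2}.
\end{equation}
This function is bounded on $(0,1]$ and tends to $a_3$ as $t\to0$.

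\smallskip\noindent We use three facts from Simon \cite{simon}. The first two follow from the monotonicity formula in Section 1 of \cite{simon}. Under \eqref{bnd:E0},
\begin{equation}\label{bnd:area}
|\Sigma\cap B_s(x)|\leq Cs^2\hbox{ for all }x\in\rr^3\hbox{ and }s>0.
\end{equation}
If $D$ is a compact surface whose boundary avoids $B_s(y)$, then
\begin{equation}\label{monot}
\frac{|D\cap B_r(y)|}{r^2}\leq\frac54\,\frac{|D\cap B_s(y)|}{s^2}+C\int_DH^2\hbox{ for }0<r\leq s.
\end{equation}
The third one is part of the graphical decomposition, Lemma 2.1 of \cite{simon}:
\begin{itemize}
\item[(S)] Assume \eqref{bnd:area}. If $y\in\Sigma$ and $E(y,\rho)$ is small enough, then for all $\sigma\in(\rho/4,\rho/2)$ outside a set of measure at most $\rho/8$, the sphere $\partial B_\sigma(y)$ is transverse to $\Sigma$, and the components of $\Sigma\cap\overline B_\sigma(y)$ that meet $B_{\rho/10}(y)$ are discs.
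\end{itemize}
All our domains satisfy \eqref{bnd:E0}, which is invariant under dilations. Unless otherwise stated, $C,c>0$ depend only on $E_0$, and in Sections \ref{sec:thin}, \ref{sec:proof} and \ref{sec:reg} only on the spectrum. We extract subsequences without changing notation, and we often drop the index $\alpha$.

\section{Flat sheets and the regularity scale}\label{sec:sheets}
We say that $(y,s)\in\Sigma\times(0,+\infty)$ is \emph{small} if $E(y,100s)\leq\eps_0$. The constant $\eps_0=\eps_0(E_0)\in(0,1)$ is fixed by the next two lemmas.

\begin{lemma}\label{lem:sheet}
Let $(y,s)$ be small. There exist $\sigma\in(25s,50s)$ and
$$\beta\leq\min\{CE(y,100s)^{1/2},10^{-2}\}$$
such that every component $D$ of $\Sigma\cap\overline B_\sigma(y)$ meeting $B_{10s}(y)$ is a disc with the following properties.
\begin{itemize}
\item[(i)] $D$ lies within distance $\beta s$ of a plane $P$, and $y\in P$ if $y\in D$. The set $B_\sigma(y)\setminus D$ has two components. Each contains one of the two caps that form $\{x\in B_\sigma(y):\hbox{\rm dist}(x,P)>\beta s\}$.
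\item[(ii)] If $y'\in D\cap B_s(y)$ and $s\leq r\leq10s$, then $0.99\leq|D\cap B_r(y')|/(\pi r^2)\leq1.01$.
\end{itemize}
\end{lemma}
\begin{proof}
We take $s=1$ and set $\eps:=E(y,100)^{1/2}$. By (S), \eqref{bnd:area} and the coarea formula, we choose $\sigma$ such that these components are discs and $\int_{\Sigma\cap\partial B_\sigma(y)}|A|\leq C\eps$. Since $\partial D$ is connected, there is a unit vector $e$ with $|\nu-e|\leq C\eps$ on $\partial D$. We may also ask that $\Sigma\cap\partial B_\sigma(y)$ has length at most $C$. Then $e\cdot z$ oscillates by at most $C\eps$ on $\partial D$.

Suppose that $\max_De\cdot z=\max_{\partial D}e\cdot z+a$ with $a>0$. For every unit vector $e'$ with $|e'-e|<a/(2\sigma)$, the function $e'\cdot z$ has an interior maximum on $D$, so $e'$ or $-e'$ is a value of $\nu$. The image of $\nu$ has area at most $\eps^2$, whence $a\leq C\eps$. The minimum is treated in the same way. So $D$ lies within $C\eps$ of a plane $P\perp e$, and $\hbox{dist}(y,P)\leq11$.

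The tangent to $\partial D$ is orthogonal to $\nu$ and to the radial direction. It is thus $C\eps$-close to the tangent of the circle $P\cap\partial B_\sigma(y)$, whose center and radius we denote by $o$ and $\rho$. So $\partial D$ covers this circle, and it does so once since it is embedded. This gives (i), and shows that $\partial D$ has length at most $2\pi\rho+C\eps$. The divergence theorem on $D$ for the field $z-o$ then gives $|D|\leq\pi\rho^2+C\eps$. By (i), the projection of $D$ on $P$ contains the disc of center $o$ and radius $\rho-C\eps$. We bound $|D\cap B_r(y')|$ and $|D\setminus B_r(y')|$ from below by the areas of their projections, and (ii) follows.
\end{proof}

We fix one such $\sigma$ for each small pair, and we transport these choices when we dilate $\Omega$. The discs of Lemma \ref{lem:sheet} are the \emph{sheets} of $(y,s)$. We let $D(y,s)$ be the sheet through $y$, and $U(y,s)$ the component of $B_\sigma(y)\setminus D(y,s)$ into which $\nu$ points. For the corresponding unit normal $e=e(y,s)$ of $P$, we have
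\begin{equation}\label{squeeze}
B_\sigma(y)\cap\{e\cdot(x-y)>\beta s\}\subset U(y,s)\subset\{e\cdot(x-y)\geq-\beta s\}.
\end{equation}

\begin{lemma}\label{lem:cons}
Let $(y,s)$ be small, $y'\in D(y,s)\cap B_{s/2}(y)$ and $s'\leq s/200$. Then $(y',s')$ is small. Inside $B_{s'}(y')$, the sets $D(y',s')$ and $U(y',s')$ coincide with $D(y,s)$ and $U(y,s)$.
\end{lemma}
\begin{proof}
Smallness is clear, and $D(y',s')\subset D:=D(y,s)$ by connectedness. If $D\cap B_{s'}(y')$ had a point outside $D(y',s')$, then $D$ would contain a second sheet of $(y',s')$ meeting $B_{s'}(y')$. Lemma \ref{lem:sheet}(ii), with the radii $10s'$ and $9s'$, would give $|D\cap B_{10s'}(y')|\geq1.7\pi(10s')^2$. Since $|D\cap B_s(y')|\leq1.01\pi s^2$, this contradicts \eqref{monot} for $\eps_0$ small. Finally, a component of $B_{s'}(y')\setminus D$ belongs to either of the two sets $U$ exactly when $\nu$ points into it.
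\end{proof}

Comparing \eqref{squeeze} at two scales, we get, for $y'$ as in Lemma \ref{lem:cons},
\begin{equation}\label{tilt:1}
|e(y',s/200)-e(y,s)|\leq CE(y,100s)^{1/2}.
\end{equation}
Since $e(y,s)\to\nu(y)$ as $s\to0$, every small pair satisfies
\begin{equation}\label{tilt:2}
|\nu(y)-e(y,s)|\leq C\sum_{i\geq0}E(y,100\cdot200^{-i}s)^{1/2}.
\end{equation}

\begin{defi}
The pair $(y,s)$ is \emph{regular} if it is small and $\Sigma\cap U(y,s)\cap B_s(y)=\emptyset$. The \emph{regularity scale} at $x\in\rr^3$ is
$$\ell(x):=\inf\{s+|x-y|:\ y\in\Sigma,\ s>0,\ (y,s)\hbox{ is not regular}\}.$$
\end{defi}
If $(y,s)$ is regular, then $U(y,s)\cap B_s(y)$ is a union of components of $\Omega\cap B_s(y)$, and the pairs $(y',s')$ of Lemma \ref{lem:cons} are regular. Other sheets may come arbitrarily close to $D(y,s)$ from the outside. The function $\ell$ is $1$-Lipschitz, and $\inf\ell>0$ because $\Sigma$ is smooth. The pair $(y,s)$ is regular whenever $s<\ell(y)$.

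\begin{defi}
Let $F\subset\rr^3$ be finite. A sequence of domains $(\Omega_\alpha)$ is \emph{flat off $F$} if $\int_{\Sigma_\alpha\cap\G}|A|^2\to0$ for every compact set $\G\subset\rr^3\setminus F$.
\end{defi}

\begin{lemma}\label{lem:flat}
Let $(\Omega_\alpha)$ be flat off $F$. Up to extraction, $\Sigma_\alpha$ converges in $\rr^3\setminus F$, in the local Hausdorff sense, to a locally finite union of parallel planes.

Let $V$ be a component of the complement of these planes such that some point of $V\setminus F$ lies in $\Omega_\alpha$ for all large $\alpha$. We call $V$ a \emph{limit region}. Then each compact subset of $V\setminus F$ lies in $\Omega_\alpha$ for large $\alpha$. Each point of $\partial V\setminus F$ is the center of a ball $B$ such that $\Omega_\alpha\cap B$ has a component whose indicator function tends almost everywhere to that of $V\cap B$.
\end{lemma}
\begin{proof}
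Let $\Sigma_\infty$ be a Hausdorff limit and let $\Sigma_\alpha\ni y_\alpha\to y\notin F$. For a small fixed $s$, the sheets of $(y_\alpha,s)$ are bounded in number by \eqref{bnd:area}, and each converges to a planar disc. Each sheet lies on one side of any other one. So the limit discs are equal or have disjoint interiors, and $\Sigma_\infty$ agrees with a plane near $y$. A plane minus $F$ is connected, so $\Sigma_\infty$ contains this whole plane. Two such planes cannot meet along a line, hence they are parallel.

The claim on compact subsets holds since $V\setminus F$ is connected and avoids $\Sigma_\infty$. For the last claim, we take $B$ small and we consider the component that contains a fixed point of $V\cap B$. It eventually contains any compact subset of $V\cap B$, and a sheet separates it from any compact subset of $B\setminus\overline V$.
\end{proof}

Where the energy is small, one irregular pair forces a large thin region:
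\begin{lemma}\label{lem:spread}
For all $T\geq1$ there exists $\delta_T>0$ with the following property. Let $x\in\Sigma$ and $s>0$ satisfy $\ell(x)\leq s$ and $E(x,s/\delta_T)\leq\delta_T$. Then $\Sigma\cap B_{3Ts}(x)$ contains an open set of area at least $T^2s^2$ made of points $z$ such that $(z,500s)$ is not regular.
\end{lemma}
\begin{proof}
We take $s=1$ and $x=0$. Arguing by contradiction, it suffices to prove the conclusion for large $\alpha$ along a sequence that is flat off $\emptyset$. There is an irregular pair $(y,s')$ with $s'+|y|<2$. We set $\rho:=10^6T$. For large $\alpha$, the pairs $(y,\rho)$ and $(y,400)$ are small, and the latter is not regular by Lemma \ref{lem:cons}. So a sheet $D'$ of $(y,\rho)$ has its interior in $U(y,\rho)$ and meets $B_{400}(y)$. By Lemma \ref{lem:flat}, $D(y,\rho)$ and $D'$ converge to parallel discs at distance at most $400$. Hence $D'$ meets $B_{500}(z)$ for all $z\in D(y,\rho)\cap B_T(y)$, and $(z,500)$ is not regular by Lemma \ref{lem:cons}. These points have area at least $\pi T^2-o(1)$.
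\end{proof}

\section{The boundary density of the heat trace}\label{sec:density}
For $\psi$ smooth on $[0,\tau]\times\overline\Omega$ and $x\in\overline\Omega$, Green's formula reads
\begin{multline}\label{green}
\psi(\tau,x)-\int_\Omega p(\tau,x,\cdot)\psi(0,\cdot)\\
=\int_0^\tau\left(\int_\Omega p(\tau-s,x,\cdot)(\partial_s-\Delta)\psi-\int_\Sigma p(\tau-s,x,\cdot)\partial_\nu\psi\right)ds.
\end{multline}
For $z\in\Sigma$ and $x\in\rr^3$, we set
$$g(z,x):=\nu(z)\cdot(x-z),\qquad k_s(z,x):=\nu(z)\cdot\nabla\Gamma_s(z-x)=\frac{g(z,x)}{2s}\Gamma_s(z-x).$$
We apply \eqref{green} to $\psi=\Gamma_{s+\eps}(\cdot-x)$ and let $\eps\to0$. For any bounded measurable $\varphi$, this gives
\begin{equation}\label{id:phi}
\int_\Omega\varphi(x)\big(p(1,x,x)-\Gamma_1(0)\big)\,dx=\int_\Sigma\zeta^\varphi,
\end{equation}
$$\hbox{where }\zeta^\varphi(z):=\int_0^1\!\!\int_\Omega\varphi(x)\,p(1-s,z,x)\,k_s(z,x)\,dx\,ds.$$
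We write $\zeta$ when $\varphi\equiv1$. After a dilation of $\Omega$ by $t^{-1/2}$, \eqref{def:rem} becomes
\begin{equation}\label{id:rem}
\Rem(t)=\int_\Sigma(\zeta-\kappa_1-\kappa_2H).
\end{equation}

\subsection{Upper bounds}
A \emph{$\Lambda$-step} from $x\in\Omega$ is a path of length at most $\Lambda d(x)$, along which $d\geq d(x)/\Lambda$, that goes from $x$ to a point $x'$ with $d(x')\geq2d(x)$. We let $d_\Omega$ be the path distance in $\overline\Omega$.

\begin{lemma}\label{lem:heat}
\begin{itemize}
\item[(i)] Let $x\in\Omega$ and let $y\in\Sigma$ be a nearest point. If $\ell(y)>10d(x)$, then there is a $3$-step from $x$.
\item[(ii)] For $x,y\in\overline\Omega$ and $\tau>0$,
$$p(\tau,x,y)\leq C\min\{\sqrt\tau,\ell(x)\}^{-3/2}\min\{\sqrt\tau,\ell(y)\}^{-3/2}e^{-c\,d_\Omega(x,y)^2/\tau}.$$
Moreover, $|\zeta|\leq C(\theta)$ on $\Sigma\cap\{\ell\geq\theta\}$ for all $\theta>0$.
\item[(iii)] If there is a $\Lambda$-step from every $x\in\Omega$ with $d(x)<1$, then $|\zeta|\leq C(\Lambda)$ on $\Sigma$.
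\end{itemize}
\end{lemma}

\subsection{Flat limits}
\begin{theorem}\label{th:soft}
Let $(\Omega_\alpha)$ be flat off $F$, let $\theta\in(0,1]$, and let $z_\alpha\in\Sigma_\alpha$ tend to $z\notin F$. Assume that
$$\ell(z_\alpha)\geq\theta\quad\hbox{and}\quad\sum_{i\geq0}E(z_\alpha,2^{-i}\theta)^{1/2}\to0.$$
Then, up to extraction, $\nu(z_\alpha)$ tends to the inner normal at $z$ of a limit region $V$. If $h\in(0,+\infty]$ is the width of $V$, then
$$\lim_{\alpha\to+\infty}\zeta(z_\alpha)=\kappa_1+(4\pi)^{-3/2}\sum_{i\geq1}he^{-i^2h^2},$$
where the sum is $0$ for $h=+\infty$. If $F=\emptyset$ and $(z_\alpha,1)$ is not regular, then $h\leq1$.
\end{theorem}

\subsection{The second order expansion}
Let $\varrho$ be any $1$-Lipschitz function on $\rr^3$ with $0\leq\varrho\leq\ell$. For $z\in\Sigma$, we set $b(z):=0$ if $\varrho(z)<1$, and otherwise
$$b(z):=\sup_{0<s\leq\varrho(z)/2}s^{-1/4}(1+s)^{-5}E(z,s)^{1/2}.$$
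Let $\mu_*$ be the restriction of $|A|^2\,d\hbox{area}$ to $\{\varrho\geq1/2\}$, and let $e_*:=\sup_x\mu_*(B_1(x))$. We bound the supremum in $b$ by a sum over dyadic $s$. By \eqref{bnd:area}, we have $\int_\G\mu_*(B_s(z))\,dz\leq Cs^2\mu_*(B_s(\G))$, and also $\mu_*(B_s(z))\leq C(1+s)^3e_*$. Therefore, for all Borel sets $\G\subset\Sigma$ and all $T\geq1$,
\begin{equation}\label{bnd:b}
\int_\G b^2\leq C\mu_*(B_T(\G))+\frac CT\Vert A\Vert_2^2\qquad\hbox{and}\qquad\int_\Sigma b^4\leq Ce_*\Vert A\Vert_2^2.
\end{equation}

For $z,z'\in\Sigma$ with $r:=|z-z'|>0$, we write $z\sim z'$ if $r<10^{-6}\min\{\varrho(z),\varrho(z')\}$ and $z,z'$ lie in the same component of $\Sigma\cap B_{200r}(\frac{z+z'}2)$. This relation is symmetric. When $\varrho(z)>0$, we set
$$R_z:=10^{-6}\varrho(z),\quad D_z:=D(z,\varrho(z)/2),\quad U_z:=U(z,\varrho(z)/2),\quad\Pi_z:=\{g(z,\cdot)>0\}.$$
Let $y\in D_z\cap B_{3R_z}(z)$ and let $y'\in\Sigma$ satisfy the distance condition with $y$. By Lemma \ref{lem:cons}, $y'\sim y$ if and only if $y'\in D_z$. We define the positive kernels
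$$n(r):=\int_0^1\Gamma_s(r)\Gamma_{1-s}(r)\frac{ds}s,$$
$$m_3(v,v'):=\frac{\sqrt\pi}2\iint_{s,s',\tau>0}\sqrt\tau\,\Gamma_s(v)\Gamma_{s'}(v')\Gamma_\tau(v+v')\frac{ds\,ds'}{ss'},\qquad\tau:=1-s-s'.$$
For $\varrho(z)\geq2$, we set $Q:=Q_1+Q_2+Q_3$, where
\begin{align*}
Q_1(z)&:=-\int_{(U_z\triangle\Pi_z)\cap B_{R_z}(z)}n(|x-z|)\,|g(z,x)|\,dx,\\
Q_2(z)&:=\frac12\int_{z'\sim z}n(|z'-z|)\,g(z,z')\,g(z',z)\,dz',\\
Q_3(z)&:=\int_{z'\sim z}\int_{z''\sim z'}m_3(z'-z,z''-z')\,g(z',z)\,g(z'',z')\,dz''dz'.
\end{align*}
Let $\omega_0$ be the function equal to $0$ on $[0,1]$, to $1$ on $[2,+\infty)$, and affine on $[1,2]$. For $N\geq1$, the truncation $Q^N$ is obtained by multiplying $n(r)$ by $1-\omega_0(r/N)$, and $m_3(v,v')$ by $(1-\omega_0(|v|/N))(1-\omega_0(|v'|/N))$.

\begin{theorem}\label{th:exp}
Let $K\geq4$, $\omega:=\omega_0(\varrho/K)$ and $J:=\int_{\Sigma\cap\{\varrho\geq K\}}e^{-c\varrho^2}$, with $c>0$ small enough. Then
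\begin{equation}\label{exp:1}
\left|\int_\Sigma\omega\,(\zeta-\kappa_1-\kappa_2H-Q)\right|\leq C\left(\sqrt{e_*}\,\Vert A\Vert_2^2+\int_{\{K/2\leq\varrho\leq3K\}}b+J+\sqrt J\right).
\end{equation}
Moreover, for $N\geq1$ and any Borel set $\G\subset\Sigma\cap\{\varrho\geq2\}$,
\begin{equation}\label{exp:2}
\int_\G|Q-Q^N|\leq Ce^{-cN^2}\qquad\hbox{and}\qquad\int_\G|Q^N|\leq C\int_{\Sigma\cap B_{4N}(\G)}b^2.
\end{equation}
The constants do not depend on $\varrho$, $K$, $N$ or $\G$.
\end{theorem}

On a graph of small slope, $Q$ is on average at most the density of $a_3$:
\begin{proposition}\label{prop:graph}
Let $N,T\geq1$. Let $D\subset\Sigma\cap\{\varrho\geq10^8N\}$ be the graph of a function $h$ over a planar disc, with $|\nabla h|\leq\eps\leq1/10$. Let $\chi:D\to[0,1]$ satisfy $|\nabla\chi|\leq C/T$ and vanish within distance $200N$ of $\partial D$. Then
$$\int_D\chi\,Q^N\leq\int_D\chi\,q(A)+\left(C\eps^2+\frac{C(N)}T+Ce^{-cN^2}\right)\int_D|A|^2.$$
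\end{proposition}

\section{Exclusion of the thin parts}\label{sec:thin}
\begin{proposition}\label{prop:thin}
There exists $S_0>0$ such that for all $\Omega\in\mathcal I$ and $s>0$,
$$a(s):=|\{z\in\Sigma:\ \ell(z)\leq s\}|\leq S_0s^2.$$
\end{proposition}
\begin{proof}
We set $S:=\sup_{s>0}a(s)/s^2$, which is finite since $\inf\ell>0$. We choose $s_0$ with $a(s_0)\geq Ss_0^2/2$. If $500s_0\geq1$, then $S\leq C|\Sigma|$ and we are done. Otherwise, we dilate $\Omega$ by $(500s_0)^{-1}$. This leaves $S$ unchanged. Now $a(1/500)\geq cS$, and the integral in \eqref{id:rem}, which we denote by $\Rem$, satisfies $\Rem\leq C$.

We fix $\theta,\eta\in(0,1)$ and $K\geq4$, and we let $T=T(\theta)\geq1$ be large. Constants denoted by $C'$ may depend on these parameters, while $C,c$ do not. We use Theorem \ref{th:exp} with $\varrho=\ell$.

\medskip\noindent{\bf Step 1: removal of the very thin parts.} Let $x_1,\dots,x_I$ be a maximal $6T$-separated family in $\Sigma\cap\{\ell\leq\theta\}$, and let $X$ be the set of these points. We apply Lemma \ref{lem:spread} with $s=\theta$ and with $T/\theta$ in place of $T$. By \eqref{bnd:E0}, its energy hypothesis fails for at most $C'$ points of $X$. The balls $B_{3T}(x_i)$ are disjoint, so
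\begin{equation}\label{thin:1}
IT^2\leq a(500\theta)+C'\leq C\theta^2S+C'.
\end{equation}
Let $\varphi:\rr^3\to[0,1]$ be $T^{-1}$-Lipschitz, equal to $0$ on $B_{7T}(X)$ and to $1$ outside $B_{8T}(X)$.

Comparison with the Dirichlet heat kernel of $B_{d(x)}(x)$ gives $p(1,x,x)-\Gamma_1(0)\geq-Ce^{-cd(x)^2}$. For $\rho\geq1$, a $1$-separated subset of $\Sigma\cap B_\rho(x_i)$ has at most $C\rho^2$ points. Indeed, $(y,1/2)$ is small for all but $C$ of its points $y$, and we use Lemma \ref{lem:sheet}(ii) and \eqref{bnd:area}. It follows that $\int_{B_{8T}(x_i)}e^{-cd^2}dx\leq CT^2$, and so
$$\int_\Omega(1-\varphi)\big(p(1,x,x)-\Gamma_1(0)\big)\,dx\geq-CIT^2.$$

Next we compare $\zeta^\varphi$ with $\varphi\zeta$. If $z\in B_{6T}(X)$, then $\varphi=0$ on $B_T(z)$, so $|\zeta^\varphi(z)|\leq C$ and $\varphi(z)=0$. At any other $z\in\Sigma$ we have $\ell(z)>\theta$. Then $p(1-s,z,x)\leq C(\theta)$ for $s\leq1/2$ and $|x-z|\leq\theta/2$, by Lemma \ref{lem:heat}(ii). For the other $(s,x)$ we have $|x-z||k_s(z,x)|\leq C(\theta)$. Hence $|\zeta^\varphi-\varphi\zeta|(z)\leq C(\theta)/T\leq1$, by the choice of $T$. If $z$ is at distance $\rho\geq1$ from $B_{8T}(X)$, this difference is at most $Ce^{-c\rho^2}$. With \eqref{bnd:area} and \eqref{id:phi}, we obtain
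\begin{equation}\label{thin:2}
\Rem\geq\int_\Sigma\varphi\,(\zeta-\kappa_1)-\kappa_2\int_\Sigma H-CIT^2.
\end{equation}

\medskip\noindent{\bf Step 2: the thick parts.} Since $a(s)\leq Ss^2$, we have $J\leq CSe^{-cK^2}$. The Cauchy-Schwarz inequality gives $\int_{\{\ell\leq3K\}}(b+|H|)\leq CK\sqrt S$. By \eqref{exp:2} and \eqref{bnd:b}, $\int\omega|Q|\leq C$. Finally, $|\zeta|\leq C$ where $\omega>0$. Thus Theorem \ref{th:exp} yields
\begin{equation}\label{thin:3}
\int_\Sigma\varphi\,\omega\,(\zeta-\kappa_1)-\kappa_2\int_\Sigma H\geq-C\left(1+K\sqrt S+Se^{-cK^2}+IT^2\right).
\end{equation}

\medskip\noindent{\bf Step 3: the parts of intermediate thickness.} For $h\leq1$, we have $\sum_{i\geq1}he^{-i^2h^2}\geq\int_1^\infty e^{-u^2}du$. We argue by contradiction with Theorem \ref{th:soft}. This gives an absolute $c_1>0$ and $\delta=\delta(\theta,\eta)>0$ such that if
$$\ell(z)\geq\theta\quad\hbox{and}\quad j(z):=\sum_{i\geq0}E(z,2^{-i}/\delta)^{1/2}\leq\delta,$$
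then $\zeta(z)\geq\kappa_1-\eta$, and $\zeta(z)\geq\kappa_1+c_1$ when $(z,1)$ is not regular. Since $\int_\Sigma E(\cdot,s)\leq Cs^2$, we have $\Vert j\Vert_2\leq C/\delta$. So $|\{j>\delta\}|\leq C'$. Also, $|\zeta|\leq C'$ where $\varphi>0$.

A maximal $(6/500)$-separated family in $\Sigma\cap\{\ell\leq1/500\}$ has at least $cS$ points, by \eqref{bnd:area}. Lemma \ref{lem:spread}, with $s=1/500$ and $T=1$, applies to all but $C$ of them. So $(z,1)$ is not regular on an open set of area at least $cS-C$. There $\ell\leq1$, and thus $\omega=0$. Altogether,
\begin{equation}\label{thin:4}
\int_\Sigma\varphi\,(1-\omega)(\zeta-\kappa_1)\geq cS-4\eta K^2S-CIT^2-C'.
\end{equation}

\smallskip\noindent From \eqref{thin:1}--\eqref{thin:4}, we get
$$\left(c-C\theta^2-Ce^{-cK^2}-4\eta K^2\right)S\leq CK\sqrt S+C'.$$
We choose $\theta$ small, $K$ large, and then $\eta$ small. This bounds $S$.
\end{proof}

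\begin{lemma}\label{lem:fat}
There exists $\eps_1\in(0,1)$ such that the following holds for the domains of $\mathcal I$, their translates and their dilates.
\begin{itemize}
\item[(i)] If $z\in\Sigma$ and $\ell(z)\leq s$, then $E(z,s/\eps_1)>\eps_1$.
\item[(ii)] If a sequence of such domains is flat off $F$, then no limit region is a slab of finite width.
\item[(iii)] If $|A|\leq1$, then $\ell\geq c$, and every point of $\Sigma$ lies on the boundary of a ball of radius $c$ contained in $\Omega$.
\end{itemize}
\end{lemma}
\begin{proof}
Point (i) is Lemma \ref{lem:spread} with $T^2>500^2S_0$.

For (ii), let $V$ be a slab of width $h$. We take $y\in\partial V$ very far from $F$, and we let $e$ be the inner normal at $y$. Let $y_\alpha\in\Sigma_\alpha$ be nearest to $y+he/4$. Then $y_\alpha\to y$, the pair $(y_\alpha,2h)$ is small, and $y+he/4\in U(y_\alpha,2h)$. By \eqref{squeeze}, $U(y_\alpha,2h)$ contains the points of $\Sigma_\alpha$ close to $y+he$. So $\ell(y_\alpha)\leq2h$. As $E(y_\alpha,2h/\eps_1)\to0$, this contradicts (i).

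If $|A|\leq1$, then $E(z,s)\leq Cs^2$, and (i) gives $\ell\geq c$. For a small fixed $s$, $D(z,s)$ is a graph with bounded second derivatives and $U(z,s)\cap B_s(z)\subset\Omega$. This proves (iii).
\end{proof}

\section{Control of the curvature: proof of Theorem \ref{th:main}}\label{sec:proof}
The main point is to bound $\sup|A|$ on $\mathcal I$. Suppose that $\Omega_\alpha\in\mathcal I$ and $r_\alpha:=(\max|A|)^{-1}\to0$. We write $\mu$ for the measure $|A|^2\,d\hbox{area}$.

\subsection{Exhaustion of the concentration points}
We first dilate $\Omega_\alpha$ by $1/r_\alpha$. Then $\max|A|=1$, and $|\nabla A|\leq C$ by Lemma \ref{lem:reg} below. So some unit ball has $\mu$-measure at least $2c_0$, where $c_0>0$ depends only on the spectrum. We use a variant of the concentration function of Lions \cite{lions}. Up to extraction,
$$\Theta(I,R):=\lim_{\alpha\to+\infty}\ \sup_{\#Y\leq I}\mu(B_R(Y))\in[2c_0,E_0]$$
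exists for all integers $I,R\geq1$. We fix $\delta\in(0,\eps_1/2)$, and $I,R$ such that $\Theta(I,R)>\sup\Theta-\delta$. We choose sets $X=X_\alpha$ of at most $I$ points with $\mu(B_R(X))\to\Theta(I,R)$. For fixed $I'$ and $R'$, we then have
$$\sup_{\#Y\leq I'}\mu\big(B_{R'}(Y)\setminus B_R(X)\big)\leq\delta+o(1).$$
We may assume that $f(R'):=\lim_\alpha\mu(B_{R'}(X))$ exists for all integers $R'$. We let $L=L_\alpha\to+\infty$ so slowly that $Lr_\alpha\to0$, that $\mu(B_{L^2}(X))\to\sup f$, and that the last inequality holds with $I'=L^{13}$ and $R'=L^2$.

We now dilate again by $1/L$, and we work in these units unless otherwise stated. Formula \eqref{id:rem} with $t=(Lr_\alpha)^2\to0$ gives
\begin{equation}\label{lim:a3}
\lim_{\alpha\to+\infty}\int_\Sigma(\zeta-\kappa_1-\kappa_2H)=a_3=\int_\Sigma q(A).
\end{equation}
For large $\alpha$, we have $|A|\leq L$, $|\nabla A|\leq CL^2$ and
\begin{align}
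&\mu(B_{R/L}(X))\geq c_0,\label{X:1}\\
&\mu\big(B_L(Y)\setminus B_{R/L}(X)\big)\leq2\delta\hbox{ whenever }\#Y\leq L^{13},\label{X:2}\\
&\mu\big(B_L(X)\setminus B_{s_\alpha}(X)\big)\to0\hbox{ whenever }Ls_\alpha\to+\infty.\label{X:3}
\end{align}
By \eqref{X:2} and Lemma \ref{lem:fat}(i), for $z\in\Sigma$,
\begin{equation}\label{X:4}
\ell(z)\leq s\leq\eps_1L\ \Longrightarrow\ \hbox{dist}(z,X)\leq s/\eps_1+R/L.
\end{equation}
We set $\varrho:=\min\{\ell,\hbox{dist}(\cdot,X)\}$. We fix $K\geq4$ and we take $\omega$ as in Theorem \ref{th:exp}. By \eqref{X:4}, for large $\alpha$,
\begin{equation}\label{X:5}
\Sigma\cap\{\varrho\leq3K\}\subset B_{K'}(X),\hbox{ where }K':=3K/\eps_1+1.
\end{equation}

\subsection{The contribution of the points close to $X$}
\noindent{\bf Step 1: $\zeta$ is bounded independently of $\alpha$.} By Lemma \ref{lem:heat}(iii), it is enough to find $\Lambda$ such that, for large $\alpha$, there is a $\Lambda$-step from every $x\in\Omega_\alpha$ with $d(x)<1$. Suppose that $d_\alpha:=d(x_\alpha)<1$ and that there is no $\Lambda_\alpha$-step from $x_\alpha$, where $\Lambda_\alpha\to+\infty$. By Lemma \ref{lem:heat}(i), a nearest point $y_\alpha\in\Sigma_\alpha$ satisfies $\ell(y_\alpha)\leq10d_\alpha$.

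\smallskip\noindent{\it Case 1: $Ld_\alpha\to+\infty$.} By \eqref{X:4}, $\hbox{dist}(x_\alpha,X)\leq Cd_\alpha$. By \eqref{X:3}, the domains $(\Omega_\alpha-x_\alpha)/d_\alpha$ are flat off the set $F$ of the finite limits of the rescaled points of $X$. They contain $B_1(0)$, so $0$ lies in a limit region $V$. By Lemma \ref{lem:fat}(ii), $V$ is a half-space or $\rr^3$. Hence a path in $V\setminus F$ joins $B_{1/2}(0)$ to a point at distance at least $3$ from $F\cup\partial V$. This gives a $\Lambda$-step from $x_\alpha$ with $\Lambda$ fixed, a contradiction.

\smallskip\noindent{\it Case 2: $Ld_\alpha$ is bounded.} Here we use the units in which $\max|A|=1$. By Lemma \ref{lem:fat}(iii), $c\leq d_\alpha\leq\rho$ for some fixed $\rho$, and $\Sigma$ has an embedded inner collar of fixed width. So, for a small fixed $c_2\leq d_\alpha$, the set $W:=\Omega\cap\{d\geq c_2\}$ is a retract of $\overline\Omega$. It is connected, and its diameter tends to $+\infty$ since the volume does.

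By Lemma \ref{lem:fat}(i) and \eqref{bnd:E0}, the set $\G:=\Sigma\cap\{\ell\leq100\rho\}$ is covered by a bounded number of balls of bounded radius. We follow a path in $W$ from $x_\alpha$ up to the first point $x'$ with $\hbox{dist}(x',\G)\geq3\rho$. This path stays in a ball of bounded radius. Using a covering of it by a bounded number of balls of radius $c_2/4$, we replace it by a path of bounded length in $\{d\geq c_2/2\}$. From $x'$, we make $3$-steps as long as $d<2\rho$. Lemma \ref{lem:heat}(i) allows this: the first nearest point is not in $\G$, and the next ones stay within $10\rho$ of it, so that $\ell>90\rho$ at all of them. We reach a point where $d\geq2\rho\geq2d_\alpha$. This is a $\Lambda$-step with $\Lambda$ fixed, again a contradiction.

\medskip\noindent{\bf Step 2:} we claim that
\begin{equation}\label{near}
\lim_{\alpha\to+\infty}\int_\Sigma(1-\omega)\big(|\zeta-\kappa_1|+|H|\big)=0.
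\end{equation}
We fix $\theta\in(0,1)$. By Step 1, \eqref{bnd:area} and the Cauchy-Schwarz inequality, $B_{3\theta}(X)$ contributes $O(\theta)$, uniformly in $\alpha$. By \eqref{X:5}, it remains to consider $\G:=\Sigma\cap B_{K'}(X)\setminus B_{3\theta}(X)$, which has bounded area. By \eqref{X:4}, $\ell\geq\eps_1\theta$ on $\G$ for large $\alpha$. By \eqref{X:3}, both $H$ and $\sum_iE(\cdot,2^{-i}\eps_1\theta)^{1/2}$ tend to $0$ in $L^2(\G)$.

Let $z_\alpha\in\G$ be any points at which this sum tends to $0$. By \eqref{X:3}, the domains $\Omega_\alpha-z_\alpha$ are flat off a finite set that does not contain $0$. Theorem \ref{th:soft} and Lemma \ref{lem:fat}(ii) give $\zeta(z_\alpha)\to\kappa_1$. Thus $\zeta\to\kappa_1$ in measure on $\G$, and in $L^1(\G)$ by Step 1. Letting $\theta\to0$ proves \eqref{near}.

\subsection{The contribution of the points far from $X$}
From now on, $C$ is independent of $\delta$, $I$, $R$ and $K$. By \eqref{X:2}, $e_*\leq2\delta$. By \eqref{X:3}, \eqref{X:5} and \eqref{bnd:b} with $T=L/2$, we have $\int_{\{\varrho\leq3K\}}b\to0$. Proposition \ref{prop:thin} and \eqref{bnd:area} give $|\Sigma\cap\{\varrho\leq s\}|\leq CIs^2$, so $J+\sqrt J\leq CIe^{-cK^2}$. We fix $N\geq1$. Then \eqref{lim:a3}, \eqref{near} and Theorem \ref{th:exp} yield
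\begin{equation}\label{far:1}
a_3\leq\int_\Sigma\omega\,Q^N+C\sqrt\delta+CIe^{-cK^2}+Ce^{-cN^2}+o(1).
\end{equation}

We set $T:=\sqrt L$. Let $(\chi_i)$ be a partition of unity of $\rr^3$ subordinate to the balls $B_T(x_i)$, $x_i\in\frac T2\mathbb Z^3$, with $|\nabla\chi_i|\leq C/T$. We say that $i$ is \emph{good} if $|A|\leq L^{-2}$ and $\varrho\geq T$ on $\Sigma\cap B_{4T}(x_i)$.

If $|A(z)|>L^{-2}$, then $E(z,1)\geq cL^{-12}$, because $|\nabla A|\leq CL^2$. By \eqref{X:4}, $\Sigma\cap\{\varrho<T\}$ meets at most $CI$ of the balls $B_{4T}(x_i)$. So at most $L^{13}$ indices are not good, for large $\alpha$. By \eqref{exp:2}, \eqref{bnd:b} and \eqref{X:2},
\begin{equation}\label{far:2}
\sum_{i\ \mathrm{not\ good}}\int_\Sigma\chi_i\,\omega\,|Q^N|\leq C\delta+o(1).
\end{equation}

Let $i$ be good. For large $\alpha$, $\omega=1$ on $\Sigma\cap B_{4T}(x_i)$. Each component of this set that meets $B_T(x_i)$ is a graph of slope $O(TL^{-2})$. We apply Proposition \ref{prop:graph} to its part above the disc of radius $3T$ centered at the projection of $x_i$. The balls $B_{4T}(x_i)$ have bounded overlap, and for good $i$ they avoid $\Sigma\cap B_{R/L}(X)$. Since $q(A)\geq|A|^2/(768\pi)$, we get from \eqref{X:1} that
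\begin{equation}\label{far:3}
\sum_{i\ \mathrm{good}}\int_\Sigma\chi_i\,\omega\,Q^N\leq a_3-\frac{c_0}{768\pi}+Ce^{-cN^2}+o(1).
\end{equation}
We insert \eqref{far:2} and \eqref{far:3} in \eqref{far:1}. We let $\alpha\to+\infty$, and then $K,N\to+\infty$. This gives $c_0\leq C\sqrt\delta$, which is false for $\delta$ small. Therefore $\sup|A|$ is bounded on $\mathcal I$.

\subsection{Conclusion}
Lemma \ref{lem:reg} now gives \eqref{est:main}, and Lemma \ref{lem:fat}(iii) gives the interior balls. Every point of $\Omega$ then lies in a ball of fixed radius contained in $\Omega$. As $\Omega$ is connected and its volume is fixed, its diameter is bounded. Each component of $\Sigma$ has $\int|A|^2\geq8\pi$, so the number of components is bounded.

Let $(\Omega_\alpha)$ be a sequence in $\mathcal I$, translated into a fixed ball. Closed immersed surfaces in a fixed ball, with bounded area and satisfying \eqref{est:main}, subconverge smoothly after reparametrization (Langer \cite{langer}, Breuning \cite{breuning}). So there are a closed surface $\Sigma_\infty$ and parametrizations $f_\alpha:\Sigma_\infty\to\Sigma_\alpha$ that converge smoothly to an immersion. For a small fixed $c$, the collars $\Psi_\alpha(z,t):=f_\alpha(z)+t\nu(f_\alpha(z))$ are embeddings of $\Sigma_\infty\times[0,2c]$, and they converge smoothly to an immersion $\Psi$.

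A local diffeomorphism that is a $C^1$ limit of injective maps is injective in the interior of its domain. So $\Psi_\alpha\circ\Psi^{-1}$ is defined near the embedded surface $\Psi(\Sigma_\infty\times\{c\})$, and it tends to the identity. With a cutoff, we extend it to diffeomorphisms of $\rr^3$ that tend to the identity. They map the compact region $M_0$ bounded by this surface onto $\Omega_\alpha\cap\{d\geq c\}$. We glue $\Sigma_\infty\times[0,c]$ to $M_0$ along $\Psi$, and we glue $\Psi_\alpha$ to these diffeomorphisms. This defines $M$ and $\Phi_\alpha$. The limit $\Phi$ is injective in the interior for the same reason as $\Psi$. The induced metrics converge smoothly, so the Neumann eigenvalues converge. Theorem \ref{th:main} is proved.

\section{The heat kernel: first estimates}\label{sec:heat}
We prove Lemma \ref{lem:heat}.

\medskip\noindent{\bf Step 1: proof of (i).} We write $d=d(x)$ and $e=e(y,10d)$. The pair $(y,10d)$ is regular and $B_d(x)\subset U(y,10d)$. By \eqref{squeeze}, $e\cdot(x-y)\geq0.9d$, and $\Omega$ contains $B_{10d}(y)\cap\{e\cdot(\cdot-y)>0.1d\}$. So the segment from $x$ to $x+3de$ is a $3$-step.

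\medskip\noindent{\bf Step 2: Sobolev inequalities.} Let $\rho>0$. Suppose that successive $\Lambda$-steps $x=x_0,x_1,\dots$ can be made until $d(x_i)\geq\rho$. We cover the $i$-th step by a chain of at most $C(\Lambda)$ overlapping balls of radius $d(x_i)/(2\Lambda)$. These balls lie in $\Omega$, within distance $C(\Lambda)d(x_i)$ of $x$, and their radii grow geometrically with $i$. Summing the Poincar\'e inequalities along this chain gives
$$|u(x)|\leq C(\Lambda)\left(\int_\Omega\frac{|\nabla u(y)|}{|x-y|^2}\,dy+\rho^{-3}\int_{\Omega\cap B_{C(\Lambda)\rho}(x)}|u|\right)\hbox{ for }u\in C^1(\overline\Omega).$$
This also holds when $d(x)\geq\rho$. If it holds at all $x\in\Omega$ in the support of $u$, then the Hardy-Littlewood-Sobolev and Young inequalities give
\begin{equation}\label{sobolev}
\Vert u\Vert_{L^6(\Omega)}\leq C(\Lambda)\left(\Vert\nabla u\Vert_{L^2(\Omega)}+\rho^{-1}\Vert u\Vert_{L^2(\Omega)}\right).
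\end{equation}

\medskip\noindent{\bf Step 3: proof of (iii).} Here \eqref{sobolev} holds for all $u$, with $\rho=1$. Nash's argument (see \cite{saloff}) gives $p(\tau,\cdot,\cdot)\leq C(\Lambda)$ for $1/2\leq\tau\leq1$. In the definition of $\zeta$, we use this bound and $\int|k_s(z,x)|\,dx\leq Cs^{-1/2}$ for $s\leq1/2$. For $s\geq1/2$, we use $|k_s|\leq C$ and $\int_\Omega p=1$.

\medskip\noindent{\bf Step 4: proof of (ii).} Let $\rho\leq\ell(x)/20$. From any point of $\Omega\cap B_\rho(x)$, we can make $3$-steps until $d\geq\rho$, since the nearest points involved lie in $B_{5\rho}(x)$. So \eqref{sobolev} holds for all $u$ supported in $B_\rho(x)$, with no condition on $\Sigma$. Moser's iteration then gives
$$u(\tau,x)^2\leq C\rho^{-5}\int_{\tau-\rho^2}^\tau\int_{\{d_\Omega(x,\cdot)<\rho\}}u^2$$
for nonnegative solutions of the Neumann heat equation. On any domain, the Davies-Gaffney inequality states that $\langle e^{\tau\Delta}f_1,f_2\rangle\leq e^{-r^2/4\tau}\Vert f_1\Vert_2\Vert f_2\Vert_2$, where $r$ is the $d_\Omega$-distance between the supports. See \cite{saloff,sturm} for both facts. We apply the first one in each variable of $p$, with $\rho=\min\{\sqrt\tau,\ell\}/20$, and then the second one. This gives the bound on $p$. The bound on $\zeta$ follows as in Step 3, since $|k_s(z,x)|\leq C(\theta)$ for $|x-z|\geq\theta/2$.

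\section{Asymptotics for the density near a flat configuration}\label{sec:soft}
We prove Theorem \ref{th:soft}. Up to extraction, $\nu(z_\alpha)\to e$. For each small fixed $s$, the pair $(z_\alpha,s)$ is regular, and $e(z_\alpha,s)\to e$ by \eqref{tilt:2}. So $U(z_\alpha,s)\cap B_s(z_\alpha)\subset\Omega_\alpha$ converges to a half-ball. Hence $e$ is the inner normal at $z$ of a limit region $V$.

Suppose that $F=\emptyset$ and that $(z_\alpha,1)$ is not regular. This pair is small, so one of its sheets meets $U(z_\alpha,1)\cap B_1(z_\alpha)$. By Lemma \ref{lem:cons} and the regularity of $(z_\alpha,\theta/400)$, this sheet avoids $B_{\theta/400}(z_\alpha)$. Its limit plane is on the side of $e$, at a distance in $(0,1]$ from $z$. So $h\leq1$.

\medskip\noindent{\bf Step 1: convergence of the kernels.} We set $u_\alpha(\tau):=p(\tau,z_\alpha,\cdot)$. By Lemma \ref{lem:heat}(ii), $\Vert u_\alpha(\tau)\Vert_2^2=p(2\tau,z_\alpha,z_\alpha)\leq C(\theta)\tau^{-3/2}$ for $\tau\leq1$. By the spectral theorem, $u_\alpha$, $\nabla u_\alpha$ and $\partial_\tau u_\alpha$ are bounded in $L^2(\Omega_\alpha)$, locally uniformly in $\tau\in(0,1]$. We extend them by $0$. Up to extraction, $u_\alpha(\tau)\rightharpoonup u(\tau)$ in $L^2(\rr^3)$ for all $\tau$, with $u\geq0$ and $\int u(\tau)\leq1$.

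Let $B$ be a ball as in Lemma \ref{lem:flat}, let $W_\alpha$ be the corresponding component, and let $f\in C_c^\infty(B)$. Then $\int_{W_\alpha}(f\partial_\tau u_\alpha+\nabla f\cdot\nabla u_\alpha)=0$. After integration against a test function in time, this passes to the limit. The same is true for balls with closure in $V\setminus F$. Since points have zero capacity, $u|_V$ is an energy solution of the Neumann heat equation in $V$.

For a small fixed $s$, let $\chi$ be a cutoff supported in $B_s(z_\alpha)$ and equal to $1$ on $B_{s/2}(z_\alpha)$. We restrict it to $U(z_\alpha,s)$ and extend it by $0$ to the rest of $\Omega_\alpha$. By \eqref{green} with $\psi=\chi$, Lemma \ref{lem:heat}(ii) and \eqref{bnd:area}, we have $\int\chi u_\alpha(\tau)\to1$ as $\tau\to0$, uniformly in $\alpha$. So $u(\tau)|_V$ tends to the Dirac mass at $z$. Therefore $u(\tau)|_V=p_V(\tau,z,\cdot)$, where $p_V$ is the Neumann heat kernel of $V$. This kernel has mass $1$, so $u=0$ outside $V$.

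\medskip\noindent{\bf Step 2: convergence of the density.} As in Section \ref{sec:heat}, the times $s\notin(\eps,1-\eps)$ contribute at most $C(\theta)\sqrt\eps$ to $\zeta(z_\alpha)$. For the other times, we use the weak convergence of Step 1. So $\zeta(z_\alpha)$ tends to the constant density $\zeta_V$ of $V$. For $V=\{0<x_3<h\}$, formula \eqref{id:phi} per unit area and the method of images give
$$2\zeta_V=\sum_{i\in\mathbb Z}\int_0^h\Gamma_1(2x_3+2ih)\,dx_3+h\sum_{i\neq0}\Gamma_1(2ih)=2\kappa_1+2(4\pi)^{-3/2}\sum_{i\geq1}he^{-i^2h^2}.$$
For a half-space, $\zeta_V=\int_0^\infty\Gamma_1(2x_3)\,dx_3=\kappa_1$. Theorem \ref{th:soft} is proved.

\section{Asymptotics for the density far from the irregular set}\label{sec:exp}
\subsection{Proof of Theorem \ref{th:exp}}
\noindent{\bf Step 1: pointwise flatness.} Let $\varrho(z)\geq1$. By \eqref{tilt:2}, we have $|\nu(z)-e(z,s)|\leq Cb(z)s^{1/4}(1+s)^5$ for $s\leq\varrho(z)/400$. We combine this with Lemma \ref{lem:cons} and \eqref{squeeze} at the scale $s=2r$, where $r:=|x-z|$. This gives
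\begin{equation}\label{pt:1}
|g(z,x)|\leq Cb(z)\,r^{5/4}(1+r)^5\hbox{ for }x\in\big(D_z\cup(U_z\triangle\Pi_z)\big)\cap B_{3R_z}(z).
\end{equation}
If $\varrho(z)\geq2$, $z'\sim z$ and $r:=|z-z'|$, then \eqref{tilt:1} at the scale $s=400r$ gives
\begin{equation}\label{pt:2}
|\nu(z)-\nu(z')|\leq C(b(z)+b(z'))\,r^{1/4}(1+r)^5.
\end{equation}
We set $F_s(r):=s^{-15/8}e^{-cr^2/s}$ for $s\in(0,1]$. By \eqref{pt:1},
\begin{equation}\label{pt:3}
|k_s(z',y)|\leq Cb(z')F_s(|z'-y|)\hbox{ for }y\sim z'\hbox{ and }\varrho(z')\geq1.
\end{equation}

\medskip\noindent{\bf Step 2: iterated integrals.} We have $\int_0^1F_s(r)\,ds\leq Cr^{-7/4}e^{-r}$. We define
$$\K f(z):=\int_\Sigma|z-z'|^{-7/4}e^{-|z-z'|}f(z')\,dz'.$$
By \eqref{bnd:area}, $\K$ has norm at most some $C_\K$ on all the spaces $L^p(\Sigma)$. We use the iteration of Rubio de Francia \cite{rdf}, and define $B\geq b$ by $B^2:=\sum_{i\geq0}(2C_\K)^{-i}\K^i(b^2)$. Then $\K(B^2)\leq CB^2$, and $\K B\leq CB$ by the Cauchy-Schwarz inequality. Also $\Vert B\Vert_p\leq2\Vert b\Vert_p$ for $p=2,4$. By \eqref{bnd:b}, the function $\mathcal E:=B^3+\K(B^3)$ satisfies
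\begin{equation}\label{cubic}
\int_\Sigma\mathcal E\leq C\Vert b\Vert_2\Vert b\Vert_4^2\leq C\sqrt{e_*}\,\Vert A\Vert_2^2.
\end{equation}
The chains $\K b$, $\K(b\K b)$ and $\K(b\K(b\K b))$ are bounded by $CB$, $CB^2$ and $C\mathcal E$. For $j=1,2,3$, we consider the loop
$$I_j(z):=\int_{s_0+\dots+s_j=1}\int_{\Sigma^j}\prod_{i=0}^jF_{s_i}(|z_i-z_{i+1}|)\prod_{i=1}^jb(z_i),\qquad z_0=z_{j+1}=z.$$
One of the times $s_i$ is at least $1/4$, and the corresponding factor $F_{s_i}$ is bounded. We drop it and integrate in the other times. What remains is a product of at most two chains issued from $z$. Hence
\begin{equation}\label{loop}
I_1\leq CB,\qquad I_2\leq CB^2,\qquad I_3\leq C\mathcal E.
\end{equation}

By \eqref{pt:1}, $|Q_1|\leq Cb^2$, $|Q_2|\leq CbI_1$ and $|Q_3|\leq CI_2$. We bound the product of the two factors $b$ by the sum of their squares. Without these factors, the integral of a loop over all its vertices but one is bounded. This gives the second estimate in \eqref{exp:2}. In $Q-Q^N$, one of the distances exceeds $N$. So we gain a factor $e^{-cN^2}$, and the first estimate follows.

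\medskip\noindent{\bf Step 3: the multiple reflection expansion.} We fix $z$ with $\varrho:=\varrho(z)\geq2$, and we drop the index $z$ from $R$, $D$, $U$ and $\Pi$. Let $\chi$ be a cutoff supported in $B_{\varrho/4}(z)$ and equal to $1$ on $B_{\varrho/8}(z)$. We restrict it to $U$ and extend it by $0$. Since $(z,\varrho/2)$ is regular, it is smooth on $\overline\Omega$. On its support $\ell\geq1$, so Lemma \ref{lem:heat}(ii) gives uniform Gaussian bounds there for $\tau\leq1$.

We apply \eqref{green} to $\chi\Gamma_s(\cdot-y)$, and we let $y$ tend to the boundary. The classical jump relation for the double layer heat potential gives
\begin{equation}\label{layer}
p(\tau,x,y)=2\Gamma_\tau(x-y)+2\int_0^\tau\!\!\int_{z'\sim y}p(\tau-s,x,z')\,k_s(z',y)\,dz'ds+O(e^{-c\varrho^2})
\end{equation}
for $\tau\leq1$, $x\in U\cap B_R(z)$ and $y\in D\cap B_{3R}(z)$. Indeed, the omitted terms involve $\Gamma_s$ and $\nabla\Gamma_s$ at distance at least $R/2$ from $y$. They are integrated against $p$, and we have $\int_\Omega p=1$ and $\int_0^1\int_{D\cap B_{\varrho/4}(z)}p\leq C$.

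In the definition of $\zeta(z)$, we may restrict $x$ to $U\cap B_R(z)$, with an error $O(e^{-c\varrho^2})$. Indeed, any other $x\in\Omega$ satisfies $d_\Omega(z,x)\geq R$. We then use Lemma \ref{lem:heat}(ii) if $|x-z|\leq\varrho/2$, and the decay of $k_s$ otherwise. We set $\tilde U:=(U\cap B_R(z))\cup(\Pi\setminus B_R(z))$ and
$$M_\tau(y):=\int_0^\tau\!\!\int_{\tilde U}\Gamma_{\tau-s}(x-y)\,k_s(z,x)\,dx\,ds.$$
The part outside $B_R(z)$ contributes $O(e^{-c\varrho^2})$. Convolution of Gaussians gives
$$|M_\tau(y)|\leq C\tau^{-1}e^{-c|y-z|^2/\tau}\leq CF_\tau(|y-z|).$$
The same bound holds with $p$ in place of $\Gamma_{\tau-s}$ and $U\cap B_R(z)$ in place of $\tilde U$.

We now use \eqref{layer} three times. By \eqref{pt:3}, the last term, which still contains $p$, is $O(I_3)$. The errors add up to $O(e^{-c\varrho^2}(1+B+B^2))$. With Young's inequality and a smaller $c$, we get
\begin{multline}\label{reflect}
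\zeta(z)=2M_1(z)+4\int_0^1\!\!\int_{z'\sim z}k_s(z',z)M_{1-s}(z')\\
+8\iint_{s+s'<1}\int_{z'\sim z}\int_{z''\sim z'}k_s(z',z)k_{s'}(z'',z')M_{1-s-s'}(z'')+O(\mathcal E+e^{-c\varrho^2}).
\end{multline}

\medskip\noindent{\bf Step 4:} we claim that for $y\in D\cap B_{3R}(z)$, $r:=|y-z|$ and $\tau\leq1$,
\begin{equation}\label{exp:M}
M_\tau(y)=\frac{\sqrt{\pi\tau}}4\,\Gamma_\tau(r)+\frac{g(z,y)}4\,\Gamma_\tau(r)+O\big(b(z)^2F_\tau(r)\big).
\end{equation}
We write $\nu=\nu(z)$ and $b=b(z)$. We set $\sigma:=s(\tau-s)/\tau$, $w:=z+\frac s\tau(y-z)$ and $u_\sigma:=\Gamma_\sigma*{\bf 1}_{\tilde U}$. We differentiate the identity $\Gamma_{\tau-s}(x-y)\Gamma_s(x-z)=\Gamma_\tau(z-y)\Gamma_\sigma(x-w)$ with respect to $z$ in the direction $\nu$. This gives
\begin{equation}\label{id:M}
M_\tau(y)=\int_0^\tau\left(k_\tau(z,y)\,u_\sigma(w)+\Big(1-\frac s\tau\Big)\Gamma_\tau(r)\,\nu\cdot\nabla u_\sigma(w)\right)ds.
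\end{equation}
If $\tilde U$ is replaced by the half-space $\{\nu\cdot(x-w)>0\}$, then $u_\sigma(w)=1/2$ and $\nu\cdot\nabla u_\sigma(w)=(4\pi\sigma)^{-1/2}$. By \eqref{pt:1}, on the symmetric difference of these two sets,
$$|\nu\cdot(x-w)|\leq Cb\,(|w-z|+|x-w|)(1+r+|x-w|)^6.$$
The kernel of $\nu\cdot\nabla u_\sigma(w)$ is $\Gamma_\sigma(x-w)\,\nu\cdot(x-w)/(2\sigma)$, which contains this small factor once more. Also $|w-z|^2/\sigma\leq r^2/(\tau-s)$. Integration in polar coordinates around $w$ then gives
$$\left|u_\sigma(w)-\frac12\right|\leq Cb\left(1+\frac r{\sqrt{\tau-s}}\right)(1+r)^6,$$
$$\left|\nu\cdot\nabla u_\sigma(w)-\frac1{\sqrt{4\pi\sigma}}\right|\leq\frac{Cb^2}{\sqrt\sigma}\left(1+\frac{r^2}{\tau-s}\right)(1+r)^{12}.$$
We insert this in \eqref{id:M}. We have $\int_0^\tau(1-s/\tau)(4\pi\sigma)^{-1/2}ds=\sqrt{\pi\tau}/4$ and $|g(z,y)|\leq Cbr(1+r)^6$. So the two errors contribute $O(b^2\tau^{-1}e^{-cr^2/\tau})$, and \eqref{exp:M} follows.

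\smallskip\noindent Next, $2M_1(z)=\int_{\tilde U}n(|x-z|)g(z,x)\,dx$, and the same integral over $\Pi$ equals $\kappa_1$. As $g(z,\cdot)>0$ exactly on $\Pi$, we get $2M_1(z)=\kappa_1+Q_1(z)$. With \eqref{exp:M} and \eqref{loop}, formula \eqref{reflect} becomes
\begin{equation}\label{exp:pt}
\zeta=\kappa_1+\lambda+Q+O(\mathcal E+e^{-c\varrho^2})\hbox{ on }\Sigma\cap\{\varrho\geq2\},
\end{equation}
where
$$\lambda(z):=\int_{z'\sim z}m(|z-z'|)\,g(z',z)\,dz',\qquad m(r):=\frac{\sqrt\pi}2\int_0^1\sqrt{1-s}\,\Gamma_s(r)\Gamma_{1-s}(r)\frac{ds}s.$$

\medskip\noindent{\bf Step 5: the linear term.} We set $\bar m(r):=\int_r^\infty m(u)u\,du$. Then $m\leq Cr^{-3}e^{-cr^2}$ and $\bar m\leq Cr^{-1}e^{-cr^2}$. Since $\int_{\rr^2}\Gamma_s(v)\Gamma_{1-s}(v)|v|^2dv=4(4\pi)^{-2}\sqrt{s(1-s)}$, we have
$$\int_{\rr^2}\bar m=\frac12\int_{\rr^2}m(v)|v|^2dv=2\kappa_2.$$
Below, $r=|z-z'|$, $\nu=\nu(z)$, $\nu'=\nu(z')$, and double integrals are over $\{z\sim z'\}$.

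We apply the formula $\int\hbox{div}_\Sigma Y=-\int H\,Y\cdot\nu'$ on $D_z$ to the field $Y(z')=\bar m(r)\nu$, cut off between the radii $R_z/4$ and $R_z/2$. There is no contribution from $z'=z$, since $\nu$ is normal to $\Sigma$ there. This gives
$$\int_{z'\sim z}m(r)\big(g(z,z')+\nu\cdot\nu'\,g(z',z)\big)\,dz'=\int_{z'\sim z}\bar m(r)H(z')\,\nu\cdot\nu'\,dz'+O(e^{-c\varrho(z)^2}).$$
By \eqref{pt:1} and \eqref{pt:2}, replacing $\nu\cdot\nu'$ by $1$ on the left costs $O(\mathcal E(z))$. We multiply by $\omega(z)$ and integrate. In the term containing $g(z,z')$ and on the right-hand side, we then replace $\omega(z)$ by $\omega(z')$. We have $|\omega(z)-\omega(z')|\leq r$, and this difference vanishes unless both points lie in $\{K/2\leq\varrho\leq3K\}$. Moreover,
$$\int_{z'\sim z}r\,\big(m(r)|g(z,z')|+\bar m(r)|H(z')|\big)\,dz'\leq Cb(z).$$
Since $\sim$ is symmetric, we obtain
$$2\int_\Sigma\omega\lambda=\iint\omega(z')H(z')\,\bar m(r)\,\nu\cdot\nu'+O\left(\int_\Sigma\mathcal E+J+\int_{\{K/2\leq\varrho\leq3K\}}b\right).$$
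Finally, we fix $z'$ and apply the divergence theorem in $U_{z'}$ to $\bar m(|x-z'|)\nu'$, with the same cutoff. We compare $U_{z'}$ with $\Pi_{z'}$ by \eqref{pt:1}. Up to $O(e^{-c\varrho(z')^2})$, this gives
$$\int_{z\sim z'}\bar m(r)\,\nu\cdot\nu'\,dz=\int_{U_{z'}\cap B_{R_{z'}}(z')}m(|x-z'|)\,g(z',x)\,dx=2\kappa_2+O(b(z')^2).$$
We have $\int\omega|H|(b^2+e^{-c\varrho^2})\leq C\Vert A\Vert_2(\Vert b\Vert_4^2+\sqrt J)$. Together with \eqref{exp:pt}, \eqref{cubic} and \eqref{bnd:b}, this proves \eqref{exp:1} and Theorem \ref{th:exp}.

\subsection{Proof of Proposition \ref{prop:graph}}
We orient the graph so that $\nu$ points upwards. For $x,x'$ in the plane, we set $G(x,x'):=h(x')-h(x)-\nabla h(x)\cdot(x'-x)$ and
\begin{multline}\label{def:Qflat}
Q^\flat(x):=\frac12\int_{\rr^2}n(v)\big(G(x,x+v)G(x+v,x)-G(x,x+v)^2\big)\,dv\\
+\iint_{\rr^2\times\rr^2}m_3(v,v')\,G(x+v,x)\,G(x+v+v',x+v)\,dv\,dv'.
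\end{multline}
In this proof, the kernels are truncated as in $Q^N$. We write $h_{vv'}:=\nabla^2h(v,v')$ and $\mathfrak e:=\int|\nabla^2h|^2$. Taylor's formula gives
\begin{equation}\label{taylor}
G(x+v,x)=\int_0^1a\,h_{vv}(x+av)\,da.
\end{equation}
So each factor $G$ has $L^2(dx)$ norm at most $\sqrt{\mathfrak e}$ times the square of the increment.

By Lemma \ref{lem:cons}, all the boundary points involved in $\chi Q^N$ lie on the graph. Near $z$, the set $U_z\triangle\Pi_z$ is the region between the graph and its tangent plane. Distances and area elements agree with their projections, and $g$ agrees with the vertical height above the tangent plane, up to factors $1+O(\eps^2)$. After a vertical integration in $Q_1$, we get $\int\chi Q^N=\int\chi Q^\flat dx+O(\eps^2\mathfrak e)$.

By the inequality $ab-a^2\leq(b^2-a^2)/2$ and a change of variables, the first term of \eqref{def:Qflat} contributes at most
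$$\frac14\iint n(v)\big(\chi(x+v)-\chi(x)\big)G(x,x+v)^2\,dv\,dx\leq\frac{C\mathfrak e}T.$$

For the second term, we claim that for $|y_1|,|y_2|\leq4N$,
\begin{equation}\label{shift}
\int\chi\,h_{vv}(\cdot+y_1)\,h_{v'v'}(\cdot+y_2)\leq\int\chi\,h_{vv}h_{v'v'}+\frac{C(N)}T|v|^2|v'|^2\mathfrak e.
\end{equation}
Translating $\chi$ by $O(N)$ produces an error of this size, so we may assume that $y_1=0$ and $|y_2|\leq8N$. We set $f:=h(\cdot+y_2)-h$, so that $\Vert\nabla f\Vert_{L^2(\mathrm{supp}\,\chi)}\leq8N\sqrt{\mathfrak e}$. Two integrations by parts give
$$\int\chi\,h_{vv}f_{v'v'}=\int\chi\,h_{vv'}f_{vv'}+\int\big(h_{vv'}\partial_v\chi-h_{vv}\partial_{v'}\chi\big)\partial_{v'}f.$$
The last integral is an admissible error. Moreover $2h_{vv'}f_{vv'}\leq h_{vv'}(\cdot+y_2)^2-h_{vv'}^2$, and one more translation of $\chi$ proves \eqref{shift}.

Since $m_3\geq0$, it follows from \eqref{taylor} and \eqref{shift} that the second term of \eqref{def:Qflat} contributes at most
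$$\int\chi\left(\frac14\iint m_3(v,v')h_{vv}h_{v'v'}\,dv\,dv'\right)dx+\frac{C(N)}T\mathfrak e.$$
Removing the truncation costs $Ce^{-cN^2}\mathfrak e$. It remains to compute the inner integral. On $\rr^2\times\rr^2$, the measure $\Gamma_s(v)\Gamma_{s'}(v')\Gamma_\tau(v+v')\,dv\,dv'$ is Gaussian, with mass $(4\pi)^{-5/2}(ss'\tau)^{-1/2}$. In each coordinate, $v$ and $v'$ have variances $2s(1-s)$ and $2s'(1-s')$, and covariance $-2ss'$. For a symmetric matrix $A$, Wick's formula then gives
\begin{multline}\label{wick}
\frac14\iint m_3\,A(v,v)A(v',v')\\
=\frac1{64\pi^2}\iint_{s+s'<1}\left(\frac{(1-s)(1-s')}{\sqrt{ss'}}(\hbox{tr}\,A)^2+2\sqrt{ss'}\,|A|^2\right)ds\,ds'\\
=\frac1{64\pi^2}\left(\frac{13\pi}{24}(\hbox{tr}\,A)^2+\frac{2\pi}{24}|A|^2\right)=q(A).
\end{multline}
Since $q(\nabla^2h)=q(A)+O(\eps^2|A|^2)$ on the graph, Proposition \ref{prop:graph} is proved.

\section{A regularity lemma}\label{sec:reg}
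\begin{lemma}\label{lem:reg}
Let $\Omega\in\mathcal I$, and let $r\in(0,1]$ satisfy $r\max|A|\leq1$. Then $r^{1+i}|\nabla^iA|\leq C(i)$ for all $i\geq0$, where $C(i)$ depends only on $i$ and on the spectrum.
\end{lemma}
The proof follows the method of Melrose \cite{melrose}, and it does not use Sections \ref{sec:thin} and \ref{sec:proof}.

\medskip\noindent{\bf Step 1: structure of the invariants.} Let $m\geq1$. In $a_{2m+3}$, the terms that are linear in $A$ are divergences. By the Gauss and Codazzi equations, $\nabla^iA$ is totally symmetric up to terms of degree at least three in $A$. So integrations by parts reduce every quadratic term to $\pm|\nabla^mA|^2$, up to terms of higher degree. Therefore
\begin{equation}\label{struct}
a_{2m+3}=\gamma_m\int_\Sigma|\nabla^mA|^2+\sum\int_\Sigma\nabla^{i_1}A*\cdots*\nabla^{i_l}A,
\end{equation}
where $\gamma_m$ is universal. In the sum, $l\geq3$ and $\sum_ki_k=2m+2-l\leq2m-1$. After further integrations by parts, $i_k\leq m$ for all $k$.

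\medskip\noindent{\bf Step 2: $\gamma_m\neq0$ for infinitely many $m$.} We take $h(x)=\cos(\xi\cdot x)$ in \eqref{def:Qflat}, without truncation, and we write the mean value of $Q^\flat$ as $\frac12\phi(|\xi|^2)$. It is an integral, against $n$ and $m_3$, of exponentials times two factors of the form $e^{i\xi\cdot v}-1-i\xi\cdot v$. The kernels have Gaussian decay and are invariant under rotations, so $\phi$ is entire. For real $\xi$, each such factor is $O((|\xi||v|)^{5/4})$. The loop estimate of Section \ref{sec:exp} then gives $|\phi(t)|\leq Ct^{5/4}$ for $t>0$. On the other hand, \eqref{wick} gives $\phi(t)=\frac{15}{1536\pi}t^2+O(t^3)$ as $t\to0$. Hence $\phi$ is not a polynomial.

We now consider the periodic slab $\{\eps\cos x_1<x_3<1\}$ and its compact quotient by $(2\pi\mathbb Z)^2$. Up to $O(e^{-c/t})$, the heat trace of the quotient is the integral of $p(t,x,x)$ over one period. We dilate by $t^{-1/2}$. The slab satisfies \eqref{bnd:area}, and $\ell\geq ct^{-1/2}$. The proof of Theorem \ref{th:exp} is local, and it applies with the constant $\varrho=ct^{-1/2}$ and with $K=4$, the integrals in $z$ being taken over one period. For small $t$, we have $\omega\equiv1$, the set $\{\varrho\leq3K\}$ is empty, and $e_*+\Vert A\Vert_2^2\leq C\eps^2$. The lower boundary is a graph of amplitude $\eps t^{-1/2}$ and frequency $\sqrt t$, over a period of area $4\pi^2/t$. We replace $Q$ by $Q^\flat$ as above, and we get
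$$\Rem(t)=2\pi^2\eps^2t^{-2}\phi(t)+O(\eps^3+e^{-c/t}).$$
Each $a_j$ with $j\geq3$ is a multiple of $\eps^2$ up to $O(\eps^3)$, and $a_{2m+3}=2\pi^2\gamma_m\eps^2+O(\eps^3)$ by \eqref{struct}. The heat expansion is uniform in $\eps$. We take $\eps=t^{m+1}$, divide by $\eps^2$ and let $t\to0$. This shows that $\gamma_m$ is the coefficient of $t^{m+2}$ in $\phi$, and Step 2 follows.

\medskip\noindent{\bf Step 3: interpolation.} We dilate $\Omega$ by $1/r$. Then $|A|\leq1$, \eqref{bnd:E0} holds, and $a_{2m+3}$ is multiplied by $r^{2m}\leq1$. We take $m$ with $\gamma_m\neq0$ and we set $Y:=1+\int|\nabla^mA|^2$. For $1\leq i\leq m$, Hamilton's inequalities (Corollaries 12.6 and 12.7 of \cite{hamilton}) state that
$$\int|\nabla^iA|^{2m/i}\leq C\Vert A\Vert_\infty^{2(m/i-1)}\int|\nabla^mA|^2,\qquad\Vert\nabla^iA\Vert_2\leq C\Vert\nabla^mA\Vert_2^{i/m}\Vert A\Vert_2^{1-i/m},$$
where $C$ depends only on $m$. Hence
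$$\Vert\nabla^iA\Vert_p\leq CY^{i/2m}\hbox{ for }0\leq i\leq m\hbox{ and }2\leq p\leq2m/i.$$
For each term of the sum in \eqref{struct}, we have $\sum_ki_k/2m<1<l/2$. So there are $p_k\in[2,2m/i_k]$ with $\sum_k1/p_k=1$. H\"older's inequality gives $|\gamma_m|Y\leq C+CY^{1-1/2m}$, and thus $Y\leq C$.

By Step 2, $m$ can be taken arbitrarily large. So every $\nabla^iA$ is bounded in $L^4$. Since $|A|\leq1$, each point of $\Sigma$ has a neighborhood in $\Sigma$ that is a graph of slope at most $1$ over a disc of fixed radius. Morrey's inequality on this disc, applied to $|\nabla^iA|$, gives the pointwise bounds. Lemma \ref{lem:reg} is proved.

\begin{thebibliography}{99}
\bibitem{anderson} M. T. Anderson, \emph{Remarks on the compactness of isospectral sets in low dimensions}, Duke Math. J. 63 (1991), 699--711.
\bibitem{bb} R. Balian and C. Bloch, \emph{Distribution of eigenfrequencies for the wave equation in a finite domain. I}, Ann. Physics 60 (1970), 401--447.
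\bibitem{bg} T. P. Branson and P. B. Gilkey, \emph{The asymptotics of the Laplacian on a manifold with boundary}, Comm. Partial Differential Equations 15 (1990), 245--272.
\bibitem{breuning} P. Breuning, \emph{Immersions with bounded second fundamental form}, J. Geom. Anal. 25 (2015), 1344--1386.
\bibitem{bpp} R. Brooks, P. Perry and P. Petersen, \emph{Compactness and finiteness theorems for isospectral manifolds}, J. Reine Angew. Math. 426 (1992), 67--89.
\bibitem{bpy} R. Brooks, P. Perry and P. Yang, \emph{Isospectral sets of conformally equivalent metrics}, Duke Math. J. 58 (1989), 131--150.
\bibitem{cy} S.-Y. A. Chang and P. Yang, \emph{Isospectral conformal metrics on $3$-manifolds}, J. Amer. Math. Soc. 3 (1990), 117--145.
\bibitem{dh} K. Datchev and H. Hezari, \emph{Inverse problems in spectral geometry}, Inside Out II, MSRI Publications 60; arXiv:1108.5755.
\bibitem{dhr} O. Druet, E. Hebey and F. Robert, \emph{Blow-up theory for elliptic PDEs in Riemannian geometry}, Mathematical Notes 45, Princeton University Press, 2004.
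\bibitem{gilkey} P. B. Gilkey, \emph{Asymptotic formulae in spectral geometry}, Chapman \& Hall/CRC, 2004.
\bibitem{gww} C. Gordon, D. Webb and S. Wolpert, \emph{Isospectral plane domains and surfaces via Riemannian orbifolds}, Invent. Math. 110 (1992), 1--22.
\bibitem{hamilton} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982), 255--306.
\bibitem{hz} A. Hassell and S. Zelditch, \emph{Determinants of Laplacians in exterior domains}, Internat. Math. Res. Notices (1999), no. 18, 971--1004.
\bibitem{hss} R. Hempel, L. Seco and B. Simon, \emph{The essential spectrum of Neumann Laplacians on some bounded singular domains}, J. Funct. Anal. 102 (1991), 448--483.
\bibitem{jw} Y. Jin and Z. Wang, \emph{The Steklov determinant and compactness of isospectral planar domains}, arXiv:2608.22330.
\bibitem{js} A. Jollivet and V. Sharafutdinov, \emph{Steklov zeta-invariants and a compactness theorem for isospectral families of planar domains}, arXiv:1611.05919.
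\bibitem{kac} M. Kac, \emph{Can one hear the shape of a drum?}, Amer. Math. Monthly 73 (1966), no. 4, part II, 1--23.
\bibitem{langer} J. Langer, \emph{A compactness theorem for surfaces with $L_p$-bounded second fundamental form}, Math. Ann. 270 (1985), 223--234.
\bibitem{lwz} Y. Li, Y. Wu and J. Zhou, \emph{Shortest closed geodesics on three-dimensional isospectral manifolds}, arXiv:2609.28380.
\bibitem{lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case. I}, Rev. Mat. Iberoamericana 1 (1985), no. 1, 145--201.
\bibitem{melrose} R. B. Melrose, \emph{Isospectral sets of drumheads are compact in $C^\infty$}, MSRI preprint, 1983.
\bibitem{ops1} B. Osgood, R. Phillips and P. Sarnak, \emph{Compact isospectral sets of surfaces}, J. Funct. Anal. 80 (1988), 212--234.
\bibitem{ops2} B. Osgood, R. Phillips and P. Sarnak, \emph{Moduli space, heights and isospectral sets of plane domains}, Ann. of Math. 129 (1989), 293--362.
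\bibitem{robert} F. Robert, \emph{Sharp multiscale control for high order nonlinear equations}, arXiv preprint, September 2025.
\bibitem{rdf} J. L. Rubio de Francia, \emph{Factorization theory and $A_p$ weights}, Amer. J. Math. 106 (1984), 533--547.
\bibitem{saloff} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, London Math. Soc. Lecture Note Series 289, Cambridge University Press, 2002.
\bibitem{simon} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993), 281--326.
\bibitem{sturm} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces. II. Upper Gaussian estimates for the fundamental solutions of parabolic equations}, Osaka J. Math. 32 (1995), 275--312.
\bibitem{zhou} G. Zhou, \emph{Compactness of isospectral compact manifolds with bounded curvatures}, Pacific J. Math. 181 (1997), 187--200.
\end{thebibliography}
\end{document}
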